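# Equivariant geometry of toric threefolds and projective bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the linearization problem for finite groups acting on smooth projective toric threefolds, including $(\mathbb P^1)^3$, and on projectivizations of equivariant rank two vector bundles over rational surfaces.

## 1. Introduction

We work over $\mathbb C$. A faithful action of a finite group $G$ on a smooth projective variety $X$ is *linearizable* if $X$ is equivariantly birational to $\mathbb P(V)$ for a representation $V$ of $G$. There are two standard necessary conditions:

- **(Am)** For every subgroup $H\subseteq G$, every $H$-invariant line bundle on $X$ admits an $H$-linearization.
- **(SP)** The $G$-module $\mathrm{Pic}(X)$ is stably permutation.

For surfaces, the linearization problem was solved in [PSY]. In dimension three, linearizations often pass through projective bundles and the no-name lemma. This is how Cheltsov, Marquand, Tschinkel and Zhang treat most of the linearizable actions on cubic threefolds with non-isolated singularities [CMTZ]. The method needs a faithful linearizable action on the base. In [CMTZ, Remark 2.2], bundles with a nonfaithful action on the base are singled out as a challenge, and the case of $(\mathbb P^1)^3$ is recorded as open.

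Rationality of three-dimensional tori over nonclosed fields was settled by Kunyavskii [Ku], and their equivariant unirationality and stable linearizability were studied in [TZ]. Nonlinearizability of toric threefolds has been proved by birational rigidity [CDK], [St] and, in examples, by Burnside invariants [KT1].

Consider $X=\mathbb P_S(E)$, where $S$ is a rational surface and $E$ is a $G$-linearized bundle of rank two. Let $K\subseteq G$ be the subgroup acting trivially on $S$. It is cyclic or dihedral, and we let $G_0$ be the centralizer in $G$ of its largest cyclic subgroup. Under (Am), the minimal model program reduces $S$ to one of the surfaces below, and the answer is as follows.

| Base $S$ | $X$ is linearizable if and only if | Proof |
|---|---|---|
| $\mathbb P^2$ | $K$ is central, or $S^G\ne\emptyset$ | 4.1 |
| $\mathbb P^1\times\mathbb P^1$, rulings preserved | $K$ is central, or $r(G)\le2$ | 5.1, 5.2 |
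| $\mathbb P^1\times\mathbb P^1$, rulings exchanged | $K=1$, or $S^G\neq\emptyset$, or $G_0$ preserves the rulings, or $G_0$ has cyclic center and $S^{G_0}\ne\emptyset$ | 5.3 |
| minimal of degree 6, $S^G=\emptyset$ | never | 6.1 |
| degree 5, acted on via $\mathfrak A_5$ or $\mathfrak S_5$ | $K=1$ | 7.1 |
| minimal, $K_S^2\le4$ | never | 7.2 |

Here $r(G)$ is a rank attached to the commutator subgroup, defined in Section 5. The table yields the following results.

- The linearizable actions on $(\mathbb P^1)^3$ are classified in Theorem 8.1.
- An action on a smooth projective toric threefold satisfying (Am) and (SP) is linearizable unless it is birational to a member of one of four explicit families, by Theorem 8.2. The group need not normalize the torus.
- The finite subgroups of the plane Cremona group that become linearizable in the space Cremona group are determined in Corollary 7.3.

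The linearizations come from a version of the no-name lemma that allows a kernel. The obstructions use the *atoms* of Katzarkov, Kontsevich, Pantev and Yu [KKPY], in the equivariant form of [CKK1]. The usual approach is to find an atom that cannot come from a blowup center. We do this for $K_S^2\le4$, extending the case of cubic surfaces in [CKK1].

For toric threefolds we instead count atoms of dimension one. This count is a birational invariant when there are no fixed points and no invariant rational curves. One action of $\mathfrak S_4$ escapes this argument, and requires a second count, made on a twisted family.

## 2. Tools from birational geometry

We write $X\sim Y$ for equivariant birationality. Actions on auxiliary varieties need not be faithful. Vector bundles are linearized and are identified with their total spaces, and $\mathbb P(E)$ parametrizes lines.

Condition (Am) is a birational invariant [BCDP, Theorem 6.1], and it passes from $\mathbb P_S(E)$ to $S$. **Throughout Sections 4–7 we assume (Am).** On a product of projective spaces, it implies that the stabilizer of each factor acts on that factor through a linear representation. In particular, an abelian subgroup cannot act on a factor $\mathbb P^1$ through the Klein four-group.

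We use equivariant weak factorization [AKMW, Theorem 0.3.1]. An equivariant birational map $X\dashrightarrow Y$ of smooth projective varieties is a composition of blowups and blowdowns with smooth invariant centers. The centers avoid any given invariant open set on which the map is an isomorphism. Each intermediate variety has an equivariant morphism to $X$ or to $Y$.

**Lemma 2.1.** *Let $B$ be an irreducible $G$-variety, and let $K$ be the kernel of the action. Two vector bundles on $B$ whose fibers are isomorphic as representations of $K$ are equivariantly isomorphic over a dense open subset.*

*Proof.* The bundle $\mathcal Hom_K(E,E')$ is $G/K$-linearized. By Galois descent, its generic fiber has a basis of invariant sections. The isomorphisms form a nonempty open subset of this fiber, so they include a point defined over the infinite field $\mathbb C(B)^G$. ∎

A bundle on an invariant open subset of a smooth surface extends to the whole surface, by taking a double dual. We may therefore change the base of $\mathbb P_S(E)$ birationally.

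Now let $X\to S$ be an equivariant morphism with general fiber $\mathbb P^1$, and suppose that some linearized line bundle has odd degree on the fibers. Twisting by the relative canonical bundle makes the degree one, and pushing forward gives $X\sim\mathbb P_S(E)$.

**Proposition 2.2.** *A rational $G$-surface satisfying (Am) is birational to one of the surfaces in the table.*

*Proof.* A minimal surface with $K_S^2\ge5$ is $\mathbb P^2$, $Q=\mathbb P^1\times\mathbb P^1$, $\mathbb F_n$, or a del Pezzo surface of degree 5 or 6 and invariant Picard rank one [DI].

The surface $\mathbb F_n$, $n\ge1$, is birational to a line bundle on some $\mathbb P(V)$. By Lemma 2.1 we can change its degree by 2, and so reach $Q$ or $\mathbb P^2$.

A fixed point on the sextic lies off the lines. Blowing it up and contracting the three conics through it gives $Q$.

On the quintic, $G$ acts through a transitive subgroup of $\mathfrak S_5$. This subgroup contains $\mathfrak A_5$ or lies in $C_5\rtimes C_4$. In the latter case $S\sim Q$ by [Wo]. ∎

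Let $G$ act faithfully on $X=\mathbb P_S(E)$, with kernel $K$ on $S$. Then $K$ embeds in $\mathsf{PGL}_2$, and the embedding lifts to $\mathsf{GL}_2$. So $K$ is cyclic, or dihedral of twice odd order. Let $K_0$ be its largest cyclic subgroup.

If $K\ne1$, then $E=L\oplus L'$ is a sum of eigenbundles of $K_0$, with characters $\psi,\psi'$, and $\psi/\psi'$ is faithful. The stabilizer of $L$ is the group $G_0$ defined above. The section $\mathbb P(L)\simeq S$ is $G_0$-invariant and is fixed pointwise by $K_0$. There are two cases.

- **$K$ is central**, possibly trivial. Then $G_0=G$, and $X$ is birational to a line bundle on $S$ on which $K$ acts by a faithful character.
- **$K$ is not central.** Then $G_0$ has index two, and elements outside $G_0$ invert $K_0$. Hence $\psi'=\psi^{-1}$, and $K_0=K\cap G_0$ has odd order greater than one.

**Lemma 2.3.** *Suppose that $K$ is not central, and that $S^{G_0}\neq\emptyset$ or $S=Q$. Then $\psi$ extends to $G_0$. Moreover $X\sim S\times\mathbb P(V)$, where $V$ is induced from a character of $G_0$ and has dihedral image of twice odd order.*

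*Proof.* We first extend $\psi^2$ to $G_0$. If there is a fixed point, use the fiber of $L^2$ there. On $Q$, the bundle $L^2$ is a product of powers of the two relative canonical bundles. It thus has a second $G_0$-linearization, trivial on $K_0$, and the two linearizations differ by a character.

A suitable power of this character is an extension $\chi$ of $\psi$ of odd order. For $g\notin G_0$, replace $\chi$ by the square root of odd order of $\chi/\chi^g$. Then $\chi^g=\chi^{-1}$, and $\chi$ still extends $\psi$. Apply Lemma 2.1 to $E$ and $V=\mathrm{Ind}_{G_0}^G\chi$. ∎

**Lemma 2.4.** *Let $H\subset\mathsf{GL}_2^n$ be a finite group containing no involution of $\{\pm1\}^n$. Then every projection of $H$ is monomial, and $[H,H]$ is abelian of odd order.*

*Proof.* All involutions of $\mathsf{SL}_2^n$ lie in $\{\pm1\}^n$, so $[H,H]$ has odd order. Hence no projection has image $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$ in $\mathsf{PGL}_2$. The projections are therefore monomial, and $[H,H]$ is diagonal. ∎

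## 3. Atoms

Let $Z$ be a smooth projective $G$-variety, possibly disconnected. Fix an invariant ample class $\omega$, and give a curve class $d$ the Novikov weight $y^{\omega\cdot d}$. Let $\tau$ be the general $G$-invariant linear combination of Hodge classes, with formal coefficients. Let $\mathbb K$ be an algebraic closure of the fraction field of $\mathbb C[[y,\tau]]$.

The big quantum product at $\tau$ makes $\mathrm H^*(Z,\mathbb K)$ a supercommutative Frobenius algebra, on which $G$ acts by automorphisms. The *atoms* of $Z$ are the generalized eigenspaces of multiplication by the Euler vector field, viewed as $\mathbb Z/2$-graded representations of $G$.

Each atom is a direct factor of the algebra, so it contains a nonzero invariant vector, namely its unit. The group enters only through its action on cohomology. If $G$ permutes the components of $Z$ transitively, the atoms are induced from those of one component.

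We rely on the following theorem.

**Theorem 3.1** ([I1], [KKPY], [CKK1, Section 2]). *Let $Z\subset X$ be a smooth invariant subvariety of pure codimension $c\ge2$, not necessarily connected. Counted with multiplicity, the atoms of $\mathrm{Bl}_ZX$ are those of $X$ together with $c-1$ copies of those of $Z$.*

The underlying decomposition of quantum cohomology is due to Iritani [I1]. It is reconstructed from explicit initial conditions, and this is the source of its equivariance; see [I2, Section 3] and [CKK2, Chapter 6].

We use two counts:

- $\nu(Z)=\nu_G(Z)$ is the number of atoms of dimension one;
- $\mu(Z)$ is the number of purely even atoms $M$ with $\dim M^G\ge2$.

Both satisfy the *blowup formula*
$$f(\mathrm{Bl}_ZX)=f(X)+(c-1)f(Z).$$

A point has one atom and $\mathbb P^1$ has two, all of dimension one. A connected curve of positive genus has a single atom, with nonzero odd part. Thus $\mu$ vanishes in dimension at most one. Also, $\nu$ vanishes on curves of positive genus and on varieties with no invariant component.

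**Lemma 3.2.** *If $f$ satisfies the blowup formula and $E$ is a bundle of rank $n$ on $Z$, then $f(\mathbb P_Z(E))=nf(Z)$.*

*Proof.* Assume $n\ge2$, and consider
$$Z\times0\ \subset\ Y=Z\times\mathbb P^1\ \subset\ M=\mathbb P(E\oplus\mathcal O)\times\mathbb P^1.$$
Blowing up $Z\times0$ and then the strict transform of $Y$ gives the value $f(M)+nf(Z)+(n-1)f(Y)$. Blowing up $Y$ and then the preimage of $Z\times0$ gives $f(M)+(n-1)f(Y)+f(\mathbb P_Z(E))$. Both varieties are the blowup of the product of the two ideals. ∎

Let $S\ne\mathbb P^2$ be a del Pezzo surface of invariant Picard rank one. It has at most three atoms, since $\dim\mathrm H^*(S)^G=3$. They cannot all have dimension one, so
$$\nu(S)\le2.\tag{3.1}$$
Equality holds for $Q$ with its rulings exchanged. Indeed, at $\tau=0$ the Euler operator has two simple nonzero eigenvalues.

We say that a $G$-variety has *property* (R) if it has no fixed point and no invariant irreducible rational curve. If $X'\to X$ is an equivariant morphism and $X$ has (R), then so does $X'$.

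**Proposition 3.3.** *If smooth projective threefolds $X\sim Y$ both have (R), then $\nu(X)=\nu(Y)$.*

*Proof.* Every intermediate variety in a weak factorization has (R). So every invariant component of a center is a curve of positive genus, and $\nu$ vanishes on all centers. ∎

The next statement is a form of the incompressible divisor argument of [KT2].

**Proposition 3.4.** *Let $X$ be a threefold with a faithful $G$-action, and let $H\subseteq G$. Suppose that $X$ contains an $H$-invariant smooth del Pezzo surface $S\neq\mathbb P^2$ with $\mathrm{rk}\,\mathrm{Pic}(S)^H=1$ and $S^H=\emptyset$. If a nontrivial element of $H$ fixes $S$ pointwise, then $X$ is not linearizable.*

*Proof.* Follow $S$ through an $H$-equivariant weak factorization of $X\dashrightarrow\mathbb P(V)$. If $S$ is never contracted, its image is fixed pointwise by a nontrivial element, so it is a plane. Otherwise $S$ is birational to the projectivized normal bundle of an invariant point or rational curve. In all cases $S\sim D$ with $\nu_H(D)\ge3$, by Lemma 3.2.

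Let $\tilde S$ be a common resolution of $S$ and $D$. It is obtained from $S$ by blowing up orbits of length greater than one. Hence $\nu_H(S)=\nu_H(\tilde S)\ge\nu_H(D)\ge3$, contradicting (3.1). ∎

## 4. Plane

In this section $S=\mathbb P(W)$, with $\dim W=3$.

**Theorem 4.1.** *The action on $X=\mathbb P_S(E)$ is linearizable if and only if $K$ is central or $S^G\ne\emptyset$.*

We state the negative part for an arbitrary base, as it is needed again in Section 6.

**Proposition 4.2.** *Suppose that $K$ is not central, and that for some $H\subseteq G$ the base is $H$-birational to $\mathbb P(W)$, with $W$ an irreducible representation of $H$. Then $X$ is not linearizable.*

*Proof.* Suppose $X\sim\mathbb P(V)$. Some nontrivial character $\theta$ of $K_0$ occurs in $V$, and $\theta\ne\theta^{-1}$ occur with equal multiplicities. So all weight spaces of $K_0$ have dimension at most two, and $G_0\subset\mathsf{GL}_2\times\mathsf{GL}_2$.

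Put $H_0=H\cap G_0$. Since $\dim W$ is odd, $W$ remains irreducible on $H_0$. A central involution of $H_0$ would act trivially on $\mathbb P(W)$, and so lie in $K_0$, which has odd order. By Lemma 2.4, $H_0$ therefore has an abelian normal subgroup of index dividing 4. Such a group has no irreducible representation of dimension 3. ∎

*Proof of Theorem 4.1.* Suppose that $K$ is central. Then $X$ is birational to a line bundle $\mathcal O(k)\otimes\chi$, for a character $\chi$ of $G$. The group $K$ acts trivially on $\mathcal O(3)\otimes\det W$, so by Lemma 2.1 we may assume $k\in\{0,\pm1\}$.

If $k=0$, then $\chi$ is faithful on $K$. Every character of $K$ then extends to $G$, and we can change $k$ to 1. A line bundle is birational to its dual, so $k=-1$ also reduces to $k=1$. Finally, $\mathcal O(1)\otimes\chi$ is open in $\mathbb P(W\oplus\chi)$.

Suppose that $K$ is not central and $S^G\ne\emptyset$. Then $S\sim W_2$, a two-dimensional representation, and $X\sim W_2\times\mathbb P(V)$ with $V$ as in Lemma 2.3. The image of $G$ in $\mathsf{GL}(V)$ contains no nontrivial scalars. By Lemma 2.1, applied on $\mathbb P(V)$, we get $X\sim W_2\otimes\mathcal O(1)$. This is open in $\mathbb P(W_2\oplus V)$.

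In the remaining case $W$ is irreducible, and Proposition 4.2 applies. ∎

## 5. Quadric

Here $S=Q$. Assume first that $G$ preserves the rulings, so that $Q=\mathbb P(V_1)\times\mathbb P(V_2)$.

**Proposition 5.1.** *If $K$ is central, then $X$ is linearizable.*

*Proof.* The threefold $X$ is birational to a line bundle $\mathcal O(a,b)\otimes\chi$. By Lemma 2.1, only the parities of $a$ and $b$ matter.

If $(a,b)=(-1,0)$, then $X\sim(V_1\otimes\chi)\times\mathbb P(V_2)$. This is birational to a bundle over a plane with a fixed point, so Theorem 4.1 applies. The case $(0,-1)$ is symmetric. If $(a,b)=(-1,1)$, then $X\sim\mathbb P(V_1\otimes\chi\oplus V_2)$. If $(a,b)=(0,0)$, every character of $K$ extends to $G$, so we can change $(a,b)$ to $(-1,1)$. ∎

If $K$ is not central, Lemma 2.3 reduces us to
$$X=\mathbb P(V_1)\times\mathbb P(V_2)\times\mathbb P(V_3).\tag{5.1}$$
Consider any faithful action of this form. By Lemma 2.4, there are coordinates $x_1,x_2,x_3$ in which $G$ normalizes the torus $T=\mathbb G_m^3$. The commutator subgroup $G'$ lies in $T$ and has odd order. An element $g$ acts on the $i$th coordinate of $T$ by a sign $\epsilon_i(g)$. Hence $G'$ is the direct product of the groups
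$$G'_\epsilon=\{a\in G' : gag^{-1}=a^{\epsilon(g)}\text{ for all }g\in G\},\qquad \epsilon\in\mathrm{Hom}(G,\{\pm1\}).$$
Writing $\mathrm{rk}$ for the minimal number of generators, put
$$r(G)=\sum_\epsilon\mathrm{rk}\,G'_\epsilon\le3.$$
This number depends only on the abstract group $G$.

We will use one observation twice. Suppose that a group normalizes the torus of $(\mathbb P^1)^n$ and moves each boundary divisor to a disjoint one. Then every invariant irreducible subvariety meets the torus. Consequently, the translations in the group act faithfully on that subvariety.

**Theorem 5.2.** *The action on (5.1) is linearizable if and only if $r(G)\le2$.*

*Proof.* Let $K_i$ be the subgroup acting trivially on the factors other than the $i$th. Suppose that some $K_i$ is central. Then $X$ is linearizable, by Proposition 5.1. Moreover $G'\cap K_i=1$, because $V_i$ is reducible if $K_i\ne1$. So $G'$ embeds in the other two coordinates, and $r(G)\le2$.

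Otherwise apply Lemma 2.3 to each factor in turn, stopping if some $K_i$ becomes central. We may thus assume that every $V_i$ has dihedral image of twice odd order. After scaling the coordinates, $G=G'\rtimes\Pi$, where $g\in\Pi$ acts by $x_i\mapsto x_i^{\epsilon_i(g)}$, and all $\epsilon_i$ are nontrivial.

Suppose $r(G)\le2$. For some $\epsilon$, the number $m$ of indices $i$ with $\epsilon_i=\epsilon$ exceeds $\mathrm{rk}\,G'_\epsilon$. A monomial change of these $m$ coordinates commutes with $\Pi$, and can be chosen so that $G'$ acts trivially on one of them, say $x_i$. Then $K_i$ is a 2-group. It is therefore central, and $X$ is linearizable.

Suppose $r(G)=3$ and $X\sim\mathbb P(V)$. The characters of $G'$ in $V$ generate the dual group. An orbit of nontrivial characters has length at least two. If the length is two, the orbit is $\{\theta,\theta^{-1}\}$ and contributes at most one to $r(G)$. So $V$ has four distinct weights, forming a single orbit.

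Thus $V$ is irreducible, and every invariant irreducible subvariety of $\mathbb P(V)$ meets the open torus given by the weight coordinates. So $G'$ acts faithfully on every invariant irreducible subvariety of $\mathbb P(V)$. The same holds on $X$, by the observation above.

A normal subgroup of odd order in a finite subgroup of $\mathsf{PGL}_2$ is cyclic, and each element acts on it by $\pm1$. Since $r(G)>1$, both $X$ and $\mathbb P(V)$ have (R). But $\nu(X)=8$ and $\nu(\mathbb P(V))=4$, contradicting Proposition 3.3. ∎

Now assume that $G$ exchanges the rulings, and let $H$ be the subgroup preserving them. Then $Q=\mathbb P(U)\times\mathbb P(U^g)$, where $U$ is a representation of $H$ and $g\notin H$.

**Theorem 5.3.** *The action on $X=\mathbb P_Q(E)$ is linearizable if and only if one of the following holds:*

1. *$K=1$;*
2. *$Q^G\ne\emptyset$;*
3. *$G_0=H$;*
4. *$Q^{G_0}\neq\emptyset$ and the center of $G_0$ is cyclic.*

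*Proof.* In case (2), projection from a fixed point gives a plane with a fixed point, and Theorem 4.1 applies.

Blowing up the two coordinate lines in $\mathbb P(\mathrm{Ind}_H^GU)$ gives $\mathbb P_Q(F)$, where $F=\mathcal O(-1,0)\oplus\mathcal O(0,-1)$. In case (1), Lemma 2.1 identifies this with $X$. In case (3) we have $K=K_0$, and all its characters extend to $H$, by Lemma 2.3. We can thus twist $U$ so that $K$ acts on it by $\psi$, and Lemma 2.1 applies again.

Assume that (1), (2) and (3) fail, so that $G_0$ exchanges the rulings. If $Q^{G_0}=\emptyset$, then Proposition 3.4, applied to $G_0$ and the section $\mathbb P(L)$, shows that $X$ is not linearizable.

It remains to treat the case where $G_0$ fixes a point $p$. Then $G_0\ne G$, and we may take $X=Q\times\mathbb P(V)$, as in Lemma 2.3. Let $\iota\in H\setminus G_0$. The points $p$ and $\iota p$ are distinct and fixed by $G_0$. They lie on no common line, since $G_0$ exchanges the rulings.

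Choose coordinates $x,y$ with $p=(0,0)$ and $\iota p=(\infty,\infty)$. Choose a coordinate $z$ on $\mathbb P(V)$ such that $G_0$ fixes $0$ and $\infty$. Then $A=H\cap G_0$ lies in the torus, and $\iota$ inverts the torus.

An involution in $A$ would commute with $\iota$, and the two would act on some factor through the Klein four-group. So $A$ has odd order. After scaling the coordinates and choosing $\iota$ in a Sylow 2-subgroup, we have
$$G=A\rtimes\langle s,\iota\rangle,\qquad s(x,y,z)=(y,x,z),\qquad\iota(x,y,z)=(x^{-1},y^{-1},z^{-1}).$$
Write $A=A_+\times A_-$, according to the action of $s$. Elements of $A_+$ have the form $(a,a,b)$, and those of $A_-$ have the form $(a,a^{-1},1)$. The center of $G_0$ is cyclic exactly when $A_+$ is.

Suppose that $A_+$ is cyclic of order $n$, generated by $(\zeta_n^a,\zeta_n^a,\zeta_n^b)$. Since $\gcd(a,b,n)=1$, there is a $k$ with $a+kb$ prime to $n$. The substitution $(x,y,z)\mapsto(xz^k,yz^k,z)$ commutes with $s$ and $\iota$. After it, $G$ acts faithfully on $Q$, and case (1) applies.

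Suppose that $A_+$ is not cyclic. Replace $G$ by the subgroup $C_\ell^2\rtimes\langle s,\iota\rangle$, where $C_\ell^2\subseteq A_+$ and $\ell$ is an odd prime. The group $C_\ell^2$ cannot act faithfully on a rational curve, so $X$ has (R). Also $\nu(X)=2\nu(Q)=4$.

If $X\sim\mathbb P(V')$, the weights of $C_\ell^2$ on $V'$ are $\theta_1^{\pm1},\theta_2^{\pm1}$, with $\theta_1,\theta_2$ independent. Accordingly $V'=V_1\oplus V_2$. Blowing up the two lines $\mathbb P(V_i)$ gives a bundle $Y$ over $\mathbb P(V_1)\times\mathbb P(V_2)$. This base has (R), by the same observation, and hence so does $Y$. Since $\nu(Y)=8$, this contradicts Proposition 3.3. ∎

## 6. Sextic del Pezzo surface

Let $S$ be the del Pezzo surface of degree 6, that is, the closure in $(\mathbb P^1)^3$ of the torus $T=\{xyz=1\}$.

**Theorem 6.1.** *If $\mathrm{rk}\,\mathrm{Pic}(S)^G=1$ and $S^G=\emptyset$, then $\mathbb P_S(E)$ is not linearizable.*

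The hardest case is $G=\mathfrak S_4=N\rtimes\mathfrak S_3$, where $N=T[2]$ acts by even sign changes and $\mathfrak S_3$ permutes $x,y,z$. This action is stably linearizable [HT].

**Proposition 6.2.** *For this action of $\mathfrak S_4$, the threefold $X=S\times\mathbb P^1$, with trivial action on $\mathbb P^1$, is not linearizable.*

*Proof.* Let $W$ be the three-dimensional representation given by the same sign changes and permutations. If $X\sim\mathbb P(V)$, then $V=W\oplus\chi$ up to a twist. Blowing up the fixed point gives $X\sim Y$, where $Y$ is the projectivization of a rank two bundle on $\mathbb P(W)$.

Both $X$ and $Y$ contain invariant rational curves. We construct a count that does not see them.

*Step 1: a twisted count.* Put
$$C=\{a^2+b^2+c^2=0\}\subset\mathbb P(W),\qquad B=C/N=\{\alpha+\beta+\gamma=0\}\subset\mathbb P^2.$$
The group $N$ acts freely on $C^\circ=\{abc\ne0\}$, and $G$ has no fixed point on $B$.

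For a smooth projective $G$-variety $Z$, form $(Z\times C^\circ)/N$, using the diagonal action of $N$. Let $G$ act on this quotient, with $N$ acting on the first factor only and $\mathfrak S_3$ acting diagonally. Choose a smooth projective equivariant compactification $Z^*\to B$, and set
$$\nu'(Z)=\nu(Z^*).$$

Two choices of $Z^*$ are related by blowups with centers over finite subsets of $B$. Such centers have no invariant component, so $\nu'$ is well defined.

Given a smooth invariant $Z_1\subset Z$, we can choose $Z^*$ so that the closure of $(Z_1\times C^\circ)/N$ is smooth. Blowing up this closure gives a model for $\mathrm{Bl}_{Z_1}Z$. Hence $\nu'$ satisfies the blowup formula, and so does
$$\lambda=2\nu'-4\nu_{\mathfrak S_3}+\nu_G.$$

*Step 2: values of $\lambda$.* For a point we have $Z^*=B$, so $\lambda=4-4+1=1$. By Lemma 3.2, $\lambda(Y)=6$.

The map
$$\phi:C^\circ\to T,\qquad(a:b:c)\mapsto(bc/a^2,\ ac/b^2,\ ab/c^2)$$
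is $G$-equivariant. The map $(s,t)\mapsto(\phi(t)^{-1}s,\,Nt)$ shows that we can take $S^*=S\times B$. Thus $\nu'(S)=2\nu(S)$. Since $N$ acts trivially on cohomology, $\nu_{\mathfrak S_3}(S)=\nu(S)$. It follows that $\lambda(S)=\nu(S)$, and $\lambda(X)\le4$ by (3.1).

For $Z=C$, the map
$$\big((x:y:z),(a:b:c)\big)\mapsto\big((x/a:y/b:z/c),(a^2:b^2:c^2)\big)$$
shows that we can take
$$C^*=\{\alpha u^2+\beta v^2+\gamma w^2=0\}\subset\mathbb P(W)\times B.$$
This is the blowup of $\mathbb P(W)$ in the orbit $(\pm1:\pm1:1)$. So $\nu'(C)=3$, and $\lambda(C)=6-8+2=0$.

Finally, let $G$ permute the components of a disconnected $Z$ transitively, and let $H$ be the stabilizer of a component $Z_0$. Then $\nu_G(Z)=0$.

If $H$ is not conjugate to $\mathfrak S_3$, then $HN\neq G$, so $Z^*$ has no invariant component. Moreover $\mathfrak S_3$ preserves no component of $Z$. Thus all terms of $\lambda(Z)$ vanish.

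If $H=\mathfrak S_3$, we can take $Z^*=Z_0\times C$, with $N$ acting trivially on $Z_0$. Then $\nu'(Z)=2\nu_{\mathfrak S_3}(Z_0)$ and $\nu_{\mathfrak S_3}(Z)=\nu_{\mathfrak S_3}(Z_0)$. Again $\lambda(Z)=0$.

*Step 3: factorization.* By Step 2, only invariant connected centers can change $\lambda$ in a weak factorization of $X\dashrightarrow Y$. Each intermediate variety maps to $S$ or to $\mathbb P(W)$. On these surfaces $G$ has no fixed points, and $N$ has finitely many. Every nontrivial normal subgroup of $G$ contains $N$. Hence an invariant connected center is a curve with a faithful $G$-action.

If the genus is zero, the curve is equivariantly isomorphic to $C$ and contributes nothing. Genus one is impossible, because $[G,G]$ is not abelian.

For higher genus we use intermediate Jacobians, as in [CG] and [KT3]. Blowing up a curve multiplies the intermediate Jacobian equivariantly by the Jacobian of that curve. The decomposition into irreducible principally polarized factors is unique, and the intermediate Jacobians of $X$ and $Y$ vanish. So the invariant connected centers of genus at least two that are blown up can be paired with those that are blown down, in such a way that paired curves have $G$-isomorphic polarized Jacobians. By the Torelli theorem, paired curves are $G$-isomorphic, and their contributions cancel.

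Thus $\lambda(X)=\lambda(Y)$, which contradicts Step 2. ∎

*Proof of Theorem 6.1.* Let $\bar G=G/K$, $A=\bar G\cap T$ and $\Pi=\bar G/A$. The group $\Pi$ is transitive on the six lines. So either it contains the inversion $-1$ of $T$, or it is the group $\mathfrak S_3$ above. It has a normal subgroup $C_3$, whose preimage in $G$ we call $H$.

The group $C_3$ has exactly three fixed points on $T/A$, and the 2-group $\Pi/C_3$ fixes one of them. Hence some point of $T$ has a stabilizer in $\bar G$ that maps isomorphically onto $\Pi$. Since $S^G=\emptyset$, it follows that $A\ne1$.

So $H$ has no fixed points on $T$. It has none on the hexagon of lines either. Contracting an $H$-invariant triple of disjoint lines gives $\mathbb P(W)$, with $W$ an irreducible representation of $H$.

If $K$ is not central, apply Proposition 4.2. If $K$ is central and nontrivial, apply Proposition 3.4. We may therefore assume that $K=1$ and $X=S\times\mathbb P^1$.

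Suppose that $|A|$ is even, so that $A\supseteq T[2]$. A lift of $-1$ would generate with $T[2]$ an abelian group, acting through the Klein four-group on the base of a conic fibration of $S$. This violates (Am). Hence $\Pi=\mathfrak S_3$, and $G$ contains the group of Proposition 6.2.

Suppose that $|A|$ is odd and $X\sim\mathbb P(V)$. The group $H$ is nonabelian, with an abelian normal subgroup of index 3. So $V=V_3\oplus\chi$ as a representation of $G$, with $V_3$ irreducible on $H$. Let $Y\to\mathbb P(V_3)$ be the blowup of the fixed point.

Since $H$ has odd order, it fixes a point on every invariant rational curve. But it has no fixed points on $X$ or $Y$, so both have (R). Now $\nu(X)\le4$ and $\nu(Y)=6$, contradicting Proposition 3.3. ∎

## 7. Surfaces of smaller degree

**Theorem 7.1.** *Let $S$ be the del Pezzo surface of degree 5, with $G$ acting through $\mathfrak A_5$ or $\mathfrak S_5$. Then $\mathbb P_S(E)$ is linearizable if and only if $K=1$.*

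*Proof.* The image of $G_0$ contains $\mathfrak A_5$. This group has no faithful two-dimensional representation, so it has no fixed point on $S$. If $K\neq1$, Proposition 3.4 applies.

For $K=1$ the construction is classical; compare [CTZ]. The forgetful map $\overline{\mathcal M}_{0,6}\to\overline{\mathcal M}_{0,5}=S$ is $\mathfrak S_5$-equivariant. Its five sections form an invariant divisor of odd degree on the fibers. Thus $\overline{\mathcal M}_{0,6}\sim\mathbb P_S(E)$, by Lemma 2.1. Kapranov's morphism [Ka] identifies $\overline{\mathcal M}_{0,6}$ birationally with the projectivized standard representation of $\mathfrak S_5$. ∎

**Theorem 7.2.** *If $S$ is a minimal rational $G$-surface with $K_S^2\le4$, then $\mathbb P_S(E)$ is not linearizable.*

*Proof.* Since $\mu$ vanishes in dimension at most one, it is a birational invariant of threefolds. By Lemma 3.2, $\mu(\mathbb P(V))=0$ and $\mu(\mathbb P_S(E))=2\mu(S)$. It suffices to show that $\mu(S)>0$.

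Let $R$ be the orthogonal complement of $\mathrm H^*(S)^G$. The surface $S$ is a del Pezzo surface of invariant Picard rank one, or a conic bundle of invariant Picard rank two. Accordingly, $R$ is the reflection representation of a Weyl group $\mathsf W$ of type $\mathsf D_5,\mathsf E_6,\mathsf E_7,\mathsf E_8$, or of type $\mathsf D_n$ with $n=8-K_S^2\ge4$. The group $\mathsf W$ acts trivially on $\mathrm H^*(S)^G$.

Deform $S$ to a general blowup of $\mathbb P^2$. Its genus zero invariants are unchanged by permutations of the points and by the standard Cremona transformation [GP, Section 5.1]. So $\mathsf W$ acts by automorphisms of the quantum algebra, preserving the atoms. The irreducible representation $R$ therefore lies in a single atom $M=M^G\oplus R$.

Suppose that $M^G$ is spanned by the unit $e$ of $M$. None of these Weyl groups has an invariant cubic form on $R$. Hence the symmetric form $(a\star b,c)$ vanishes on $R$, and
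$$a\star b=\frac{(a,b)}{(e,e)}\,e\qquad\text{for }a,b\in R.$$
Associativity gives $(a,b)c=(b,c)a$ for all $a,b,c\in R$. This is impossible, since the pairing on $R$ is nondegenerate and $\dim R>1$. Thus $\dim M^G\ge2$. ∎

This completes the proof of the table. The case $K=1$ gives the following.

**Corollary 7.3.** *Let $G$ act faithfully on a rational surface $S$ and trivially on $\mathbb P^1$. Then $S\times\mathbb P^1$ is linearizable if and only if $S$ satisfies (Am) and is equivariantly birational to $\mathbb P^2$, to $\mathbb P^1\times\mathbb P^1$, or to the del Pezzo surface of degree 5.*

**Remark 7.4.** Suppose that $G$ acts on a $\mathbb P^1$-bundle $X\to S$, with no linearization given. If $\mathrm H^1(G,\mathrm{Pic}(S))=0$, some invariant class has degree one on the fibers. Then either (Am) fails, or $X=\mathbb P_S(E)$ for a linearized $E$, and the table applies. We do not treat bundles over nontoric surfaces that have no such invariant class.

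## 8. Toric threefolds

**Theorem 8.1.** *A faithful action of $G$ on $X=(\mathbb P^1)^3$ is linearizable if and only if it satisfies (Am) and one of the following holds:*

1. *$G$ preserves each factor, and $r(G)\le2$;*
2. *$G$ preserves exactly one factor, and the projection to the other two satisfies one of the conditions of Theorem 5.3;*
3. *$G$ is transitive on the factors, and has a fixed point or an invariant irreducible curve of degree $(1,1,1)$.*

*Proof.* Assume (Am). The intransitive cases are Theorems 5.2 and 5.3, so let $G$ be transitive.

If there is a fixed point, $X$ contains an invariant $\mathbb A^3$ with a linear action. If there is an invariant irreducible curve of degree $(1,1,1)$, identify it with the diagonal. Then $G\subset\mathsf{PGL}_2\times\mathfrak S_3$. The triples of distinct points form a copy of $\mathsf{PGL}_2\subset\mathbb P^3$, on which $G$ acts by left and right multiplication. The resulting action on $\mathbb P^3$ is linear, by (Am).

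Conversely, suppose that $X$ is linearizable, and let $G_1$ be the subgroup preserving all factors. By Lemma 2.4, $G_1$ acts on the first factor through a cyclic or dihedral group. So does the stabilizer of that factor, which contains $G_1$ with index at most two. This stabilizer thus preserves a pair of points. If $G_1$ acts through a nontrivial cyclic group, we take the pair to be its fixed points.

Transporting the pair to the other factors gives a torus $T$ normalized by $G$. Let $\Pi\subseteq\{\pm1\}\wr\mathfrak S_3$ be the image of $G$. The group $\Pi\cap\{\pm1\}^3$ either contains all even sign changes or consists of scalars.

In the first case $G_1$ has no fixed point on any factor, by our choice of $T$. So $G_1$ is nonabelian, by (Am). The three characters $\epsilon_i$ of $G_1$ are distinct and are permuted transitively by $G$. Hence $r(G_1)=3$, contradicting Theorem 5.2.

In the second case $\Pi$ has a normal subgroup of order 3. After inverting some coordinates, $\Pi\subseteq\mathfrak S_3\times\{\pm1\}$. If $\Pi\subseteq\mathfrak S_3$, then $G$ fixes the origin.

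Otherwise, the quotient by the diagonal subtorus is an equivariant map $X\dashrightarrow S$, where $S$ is the sextic del Pezzo surface, and $\Pi$ is transitive on its lines. The bundle $\mathcal O(1,1,1)$ is linearized and has degree 3 on the general fiber, so $X\sim\mathbb P_S(E)$. By Theorem 6.1, $G$ fixes a point of $S$, necessarily off the lines. The closure of the fiber of $T$ over this point is the required curve. ∎

**Theorem 8.2.** *Let $X$ be a smooth projective toric threefold, and let $G\subset\mathrm{Aut}(X)$ be a finite subgroup satisfying (Am) and (SP). Then $X$ is equivariantly birational to a linear $\mathbb P^3$, to $(\mathbb P^1)^3$, or to $\mathbb P_S(E)$ with $S$ a toric surface. The action is nonlinearizable if and only if it is birational to one of the following:*

1. *$\mathbb P_{\mathbb P^2}(E)$, where $K$ is not central and $G$ has no fixed point on $\mathbb P^2$;*
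2. *$\mathbb P_S(E)$, where $S$ is a minimal sextic del Pezzo surface without fixed points;*
3. *$\mathbb P_Q(E)$, where $K\ne1$, $Q^G=\emptyset$, the group $G_0$ exchanges the rulings, and either $Q^{G_0}=\emptyset$ or the center of $G_0$ is not cyclic;*
4. *$(\mathbb P^1)^3$, where the subgroup $G_1$ preserving all factors has $r(G_1)=3$.*

*Proof.* Minimal models of toric surfaces have degree at least 6. So the list follows from the first assertion, the table, and the proof of Theorem 8.1. It remains to prove the first assertion.

The Cox ring of $X$ is a polynomial ring [Co]. An extension $\tilde G$ of $G$ by the Néron–Severi torus $T_{\mathrm{NS}}$ acts on it. As $\tilde G$ is reductive, we can choose generators of the ring that span a $\tilde G$-stable subspace. Let $V_1,\dots,V_m$ be the $T_{\mathrm{NS}}$-weight spaces of the dual of this subspace. Then
$$X\sim X^\circ=\prod_i(V_i\setminus0)\big/T_{\mathrm{NS}}\ \longrightarrow\ B=\prod_i\mathbb P(V_i).$$
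The map to $B$ is a torsor under $T=\mathbb G_m^m/T_{\mathrm{NS}}$, and $G$ acts compatibly on $X^\circ$, $B$ and $T$.

*Case $\dim B=3$.* Then $X\sim B$, which is $\mathbb P^3$, $\mathbb P^2\times\mathbb P^1$ or $(\mathbb P^1)^3$.

*Case $\dim B=2$.* Then $X^\circ$ compactifies equivariantly to a $\mathbb P^1$-bundle over $B$. Since $\mathrm{Pic}(B)$ is a permutation module, Remark 7.4 applies.

*Case $\dim B=1$.* The class of the torsor is an invariant cocharacter $n$ of $T$. If $n=0$, then $X^\circ=\mathbb P^1\times T$. The action is a product action, since maps $\mathbb P^1\to T$ are constant. Thus $X\sim S\times\mathbb P(V)$.

If $n\ne0$, its image $T_1\subset T$ commutes with $G$. The quotient $X^\circ/T_1$ is $\mathbb P^1\times\mathbb G_m$, again with a product action. So $X$ is birational to a line bundle on $Q$.

*Case $\dim B=0$.* Then $G$ acts on $X^\circ\simeq T$, normalizing the torus. The character lattice $M$ fits into an exact sequence
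$$0\to M\to\mathbb Z^m\to\mathrm{Pic}(X)\to0,$$
whose middle term is a permutation module. By (SP), a torus over a nonclosed field with character module $M$ is stably rational.

We now use Kunyavskii's classification [Ku], in the form given in [Le]. The finite subgroups of $\mathsf{GL}_3(\mathbb Z)$ that give stably rational tori are, up to conjugacy, the subgroups of four groups. These are the symmetry groups of the fans of
$$\mathbb P^3,\qquad(\mathbb P^1)^3,\qquad\mathbb P^1\times S_6,\qquad\mathbb P_Q\big(\mathcal O\oplus\mathcal O(1,1)\big),$$
where $S_6$ is the sextic del Pezzo surface. So $G$ acts regularly on one of these models. By (Am), each of them has the asserted form. ∎

**Remark 8.3.** Every action on $X=(\mathbb P^1)^3$ satisfying (Am) is stably linearizable. Indeed, $V_1\oplus V_2\oplus V_3$ is then a representation of $G$. It is birational to a rank three bundle on $X$, and hence to $X\times\mathbb A^3$. So stable birational invariants cannot detect the nonlinearizable actions satisfying (Am) in Theorem 8.1.

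For example, let $G=C_{105}\rtimes C_2^2$ act on the three factors through dihedral groups of orders 6, 10 and 14, with the three distinct nontrivial characters of $C_2^2$ as $\epsilon_1,\epsilon_2,\epsilon_3$. This group has faithful linear actions on $\mathbb P^3$. Since $r(G)=3$, the action on $(\mathbb P^1)^3$ is birational to none of them.
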